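\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}

\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frakP}{\mathfrak{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
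\newcommand{\leg}[2]{\left(\tfrac{#1}{#2}\right)}

\begin{document}

\title{Hybrid $L^4$-bounds for newforms of square level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ki proved the conjectured bound for the $L^4$-norm of Hecke--Maass forms of level one, and Fischer proved its analog for powers of a fixed prime. We prove the conjectured bound for all newforms of odd square level, uniformly in the level and the eigenvalue. For a general odd level, our bound for the fourth moment loses only the squarefree part of the level.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Suppose that $f$ is a Hecke--Maass cuspidal newform on $\Gamma_0(N)$ with trivial character and Laplace eigenvalue $\frac14+t^2$, and put $T:=2+|t|$. We take all norms with respect to the hyperbolic \emph{probability} measure $\mu_N$ on $\Gamma_0(N)\backslash\mathbb{H}$, and we assume that $\|f\|_2=1$. The \emph{$L^4$-norm problem} asks for the bound
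\begin{equation}\label{conj}
\|f\|_4\ll_\eps (NT)^{\eps}.
\end{equation}
For $N=1$ this goes back to a conjecture of Iwaniec and Sarnak \cite{IS}. In view of Watson's formula \cite{Watson}, it is an averaged form of the Lindel\"of Hypothesis for triple product $L$-functions.

In a recent paper, Ki \cite{Ki} proved \eqref{conj} for $N=1$, improving on work of Humphries and Khan \cite{HK}. He avoided $L$-functions and used the oscillation of the Bessel functions in the Fourier expansion of $f$. Fischer \cite{Fischer} then treated the \emph{depth aspect}, obtaining $\|f\|_4\ll_{p,\eps}N^\eps$ when $N=p^n$ with $p$ fixed.

Much less is known when the primes dividing $N$ vary. For prime level and bounded $t$, Blomer \cite{Blomer} proved \eqref{conj} on average over $f$. The bounds for individual forms of prime level, such as that of Buttcane and Khan \cite{BK}, lose a power of $N$. For square $N$, Saha's sup-norm bound \cite{Saha}
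\begin{equation}\label{sup}
\|f\|_\infty\ll_\eps N^{1/4+\eps}T^{5/12+\eps}
\end{equation}
gives $\|f\|_4\ll N^{1/8+\eps}T^{5/24+\eps}$. On compact quotients, Marshall \cite{Marshall} obtained $N^{1/16}$ when $t$ is bounded, $N=p^2$, and the component at $p$ is a principal series.

Here we settle \eqref{conj} for every odd square level. We write $N=N_0M^2$ with $N_0$ squarefree.

\begin{theorem}\label{mainthm}
If $N$ is odd, then for every $\eps>0$ we have
\[
\|f\|_4^4\ll_\eps N_0\,(NT)^\eps,
\]
where the implied constant depends only on $\eps$. In particular, \eqref{conj} holds whenever $N$ is an odd square.
\end{theorem}

\medskip
\noindent{\it Three remarks.}

\smallskip
\noindent
(1) The case $N=1$ is Ki's theorem. The case $N=p^n$ gives Fischer's bound for odd $p$, uniformly in $t$ and with explicit dependence on $p$. We use neither result.

\smallskip
\noindent
(2) The proof also applies to $y^{k/2}f(z)$ when $f$ is a holomorphic newform of weight $k$. One takes $T=2$ and lets the constant depend on $k$.

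\smallskip
\noindent
(3) We do not treat even levels, and \eqref{conj} remains open when $N_0$ is large. For squarefree $N$, the theorem is of interest only for its dependence on $T$.

\begin{corollary}\label{cor}
If $N$ is an odd square, then the following are true.
\begin{enumerate}
\item Every measurable set $\Omega$ satisfies $\int_\Omega|f|^2d\mu_N\ll_\eps\mu_N(\Omega)^{1/2}(NT)^\eps$.
\item We have $\|f\|_1\gg_\eps(NT)^{-\eps}$.
\item For $r\ge4$ we have $\|f\|_r\ll_\eps (N^{1/4}T^{5/12})^{1-4/r}(NT)^\eps$.
\end{enumerate}
\end{corollary}

\begin{example}
Let $N=p^4$, and let $p\to\infty$ with $t$ bounded. The depth aspect bound does not apply, and \eqref{sup} gives $\|f\|_4\ll p^{1/2+\eps}$. Theorem~\ref{mainthm} gives $\|f\|_4\ll p^\eps$, and this persists when $t$ is as large as any fixed power of $p$.
\end{example}

\begin{example}
If $N$ is odd and powerful, then $N_0\le N^{1/3}$, and so $\|f\|_4\ll N^{1/12+\eps}T^\eps$.
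\end{example}

Following Ki, we expand $|f|^4$ as a sum over $m_1+m_2=m_3+m_4$, and we seek no cancellation among the Hecke eigenvalues. As in \cite{Marshall,Saha}, we first replace $f(z)$ by $f(z/M)$. The difficulty is that we cannot afford to lose even $p^{1/2}$ at a prime $p\mid M$, so that square-root cancellation in the local sums is not enough. Instead we compute these sums. The Fourier coefficients of $f^2$ are shifted convolution sums weighted by products of two Bessel functions. Once the shift is fixed, a suitable integral transform of such a product depends on its two frequencies essentially only through their product. This holds at the real place. It also holds at $p$, after the range of integration has been enlarged by positivity.

In Section~\ref{nuts} we recall what we need about newforms and their local components. In Section~\ref{proofs} we estimate the local correlations, and we combine them by a lattice point count to prove Theorem~\ref{mainthm} and Corollary~\ref{cor}.

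\section{Nuts and Bolts}\label{nuts}

Throughout, $N$ is odd, $z=x+iy$, and $e(x):=e^{2\pi ix}$. Implied constants depend at most on $\eps$, whose value may change from line to line.

\subsection{Fourier expansions}

We have
\[
f(z)=C_f\sqrt y\sum_{m\ne0}\lambda(m)\calK(2\pi|m|y)e(mx),\qquad \calK(y):=\cosh(\pi t)^{1/2}K_{it}(y),
\]
where $\lambda(1)=1$ and $\lambda(-m)=\pm\lambda(m)$. The following facts are well known.

\begin{lemma}\label{standard}
The following are true.
\begin{enumerate}
\item We have $|\Im t|\le\frac7{64}$. The Satake parameters of a newform at a prime $p$ not dividing its level have absolute value at most $p^{7/64}$.
\item We have $C_f\ll(NT)^\eps$.
\item For $X\ge1$ we have $\sum_{1\le m\le X}|\lambda(m)|^4\ll X(NTX)^\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim (1) is due to Kim and Sarnak \cite{KS}, and (2) to Hoffstein and Lockhart \cite{HL}. For (3), let $\Pi:=1\boxplus\operatorname{Sym}^2f$, which is automorphic by \cite{GJ}. Comparing Euler products and using (1), we get $\sum_{m\geq 1}|\lambda(m)|^4m^{-1-\eps}\ll N^\eps L(1+\eps,\Pi\times\Pi)$. This is $O((NT)^\eps)$ by Theorem 2 of \cite{Li}.
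\end{proof}

For a prime $p\mid M$ we write
\[
p^{2n+\iota}\,\|\,N,\qquad \iota\in\{0,1\},\qquad q:=p^n.
\]
Let $\psi_p$ be the $p$-component of the standard character of $\Q\backslash\A$, and let $\psi(x):=\psi_p(x/M)$. The kernel of $\psi$ is $q\Z_p$. We suppress the dependence of $n,\iota,q,\psi$ on $p$. We realize the local component $\pi_p$ of $f$ in its Kirillov model with respect to $\psi$, and we define
\[
b_p(m,c):=|m|_p^{-1/2}\left(\pi_p\mat{1}{0}{-c}{1}\one_{\Z_p^\times}\right)(m)\qquad(c\in p^\iota\Z_p).
\]
We shall see in Section~\ref{proofs} that this vanishes unless $m\in\Z_p$. For an integer $m\neq0$, let $m^*$ be obtained from $m$ by removing all prime factors which divide $M$.

\begin{lemma}\label{reduction}
Let $y_0:=\sqrt3/(2N_0)$, and let $\E$ denote the average over $x_p\in\Z_p$ and $c_p\in p^\iota\Z_p$ for all $p\mid M$. Then
\[
\|f\|_4^4\ll\frac{(NT)^\eps}{M^2}\int_{y_0}^\infty\!\!\int_0^1\E\,\Big|\sum_{m\ne0}\lambda(m^*)\calK\Big(\frac{2\pi|m|y}M\Big)e\Big(\frac{mx}M\Big)\prod_{p\mid M}\psi(mx_p)b_p(m,c_p)\Big|^4y\,dx\,dy.
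\]
\end{lemma}

\begin{proof}
Let $\varphi$ be the adelization of $f$, translated on the right by $\mat M001$ at all finite places. With $g_z:=\mat yx01$ at the real place, we have $\varphi(g_z)=f(z/M)$. Put
\[
\Theta(z):=\int_{K_0(N_0)}|\varphi(g_zk)|^4dk,
\]
where $dk$ is the Haar probability measure. Then $\|f\|_4^4=\int\Theta\,d\mu_{N_0}$.

By Atkin--Lehner theory, $|\varphi|$ is right invariant under $\mat01p0\in\GL_2(\Q_p)$ for $p\mid N_0$, and under $\mat0110\in\GL_2(\Q_p)$ for all other $p$. Hence $\Theta$ is invariant under the Atkin--Lehner involutions of $\Gamma_0(N_0)$. Together with $\Gamma_0(N_0)$, these move every point into the region $y\ge y_0$ (see \cite{HT}). It follows that
\[
\|f\|_4^4\ll N_0^{-1+\eps}\int_{y_0}^\infty\!\!\int_0^1\Theta(z)\frac{dx\,dy}{y^2}\ll N^\eps\int_{y_0}^\infty\!\!\int_0^1\Theta(z)\frac{dx\,dy}{y}.
\]

Only the components $k_p$ with $p\mid M$ matter, and $\varphi$ is right invariant under diagonal matrices in $\GL_2(\Z_p)$. Modulo these, the matrices $\mat1{x_p}01\mat10{-c_p}1$ cover $K_0(p)$ if $\iota=1$. If $\iota=0$, then they and their right translates by $\mat0110$ cover $\GL_2(\Z_p)$. So we may replace $\int dk$ by $\E$, at the cost of a factor $2$ for each $p\mid M$.

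For $p\mid M$ the local $L$-factor of $f$ is $1$, and so the component of $\varphi$ at $p$ is $\one_{\Z_p^\times}$ in our Kirillov model. The Whittaker expansion of $\varphi(g_zk)$ is therefore $C_f(y/M)^{1/2}$ times the sum in the statement. Lemma~\ref{standard} (2) completes the proof.
\end{proof}

\subsection{The local components}\label{local}

Fix $p\mid M$. Since $p$ is odd, $\pi_p$ is attached to a quadratic \'etale algebra $E/\Q_p$ and a character $\xi$ of $E^\times$ (see \S\S1--4 of \cite{JL} and Chapter 5 of \cite{BH}). Let $\calO$ be the maximal order of $E$, let $\frakP$ be its radical, and let $\calO^1$ be its group of norm one units. We may assume the following.
\begin{itemize}
\item The algebra $E$ is split or unramified if $\iota=0$, and is ramified if $\iota=1$.
\item The conductor of $\xi$ is $\frakP^a$ with $a:=(1+\iota)n$, and $\xi|_{\Q_p^\times}$ is the quadratic character of $E$. In particular, $\xi(\bar v)=\xi(v)^{-1}$.
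\item If $E$ is a field, then $\xi$ is nontrivial on $\calO^1$. If $E$ is split, then $\xi(v_1,v_2)=\chi(v_1/v_2)$, and $\pi_p$ is the generic constituent of the principal series of $(\chi,\chi^{-1})$.
\end{itemize}
We call $p$ \emph{exceptional} if $E$ is split and $\chi^2$ is unramified, which forces $n=1$. In all other cases $\xi$ is unitary.

There is a $\kappa\in E$ with $\Tr\kappa=0$ and $\kappa\calO=\frakP^{-\iota}$ for which
\begin{equation}\label{kappa}
\xi(1+w)=\psi(\Tr\kappa w)\quad(w\in\frakP^{\lceil a/2\rceil}),\qquad \xi(v)=\psi(\Tr(\kappa\log v))\quad(v\in1+\frakP).
\end{equation}
When $p=3$ and $\iota=1$, the second formula is asserted only on $1+\frakP^2$.

In the Weil representation of $\SL_2(\Q_p)$ on Schwartz functions on $E$, the matrix $\mat1c01$ multiplies by $\psi(c\Nm u)$. The matrix $\mat01{-1}0$ acts, up to a constant, by the Fourier transform with kernel $\psi(\Tr u\bar v)$. This representation is unitary. On the subrepresentation generated by $\Phi_0:=\xi^{-1}\one_{\calO^\times}$, the map
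\begin{equation}\label{weil}
\Phi\longmapsto\Big(m\mapsto|m|_p^{1/2}\sum_{u\in E^\times/\calO^1,\ \Nm u=m}\xi(u)\Phi(u)\Big)
\end{equation}
is an $\SL_2(\Q_p)$-equivariant map to the Kirillov model of $\pi_p$ (see \cite{JL}). It sends $\Phi_0$ to the indicator function of $\Nm\calO^\times$. This group is $\Z_p^\times$ if $\iota=0$, and is the group of unit squares if $\iota=1$.

By the theory of Gauss sums, the Fourier transform of $\Phi_0$ is a multiple of $\xi^{-1}\one_{\kappa\calO^\times}$. Since $\mat10{-c}1$ is conjugate to $\mat1c01$ by $\mat01{-1}0$, it sends $\Phi_0$ to
\begin{equation}\label{Phi}
\Phi_c(u)=\frac1G\int_{\kappa\calO^\times}\xi(v)\psi(\Tr uv+c\Nm v)\,dv,
\end{equation}
where $G$ is the Gauss sum which makes $\Phi_0(1)=1$. In particular, we have
\begin{equation}\label{scale}
\xi(u)\Phi_c(u)=\Phi_{c/\Nm u}(1)\qquad(u\in\calO^\times).
\end{equation}

\subsection{Two elementary lemmas}

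Let $\Lambda$ be $\Z_p$ or $\Z_p^\times$. We call a function $H$ on $\Lambda$ \emph{simple} if $H(X)=\beta X+pH_1(X)$, where $\beta\in\Z_p^\times$ and $H_1:\Lambda\to\Z_p$ is $1$-Lipschitz. If $\Lambda=\Z_p^\times$, then we also allow $\beta/X$ in place of $\beta X$.

\begin{lemma}\label{simple}
If $H$ is simple and $b\in\Z_p$, then
\[
\Big|\int_\Lambda\psi(bH(X))\,dX\Big|=\Big|\int_\Lambda\psi(bX)\,dX\Big|\le\frac{(b,q)}q.
\]
\end{lemma}

\begin{proof}
The function $H$ is an isometry of $\Lambda$, and so it preserves Haar measure. The second integral is $\one_{q\mid b}$ or $\one_{q\mid b}-p^{-1}\one_{q\mid pb}$.
\end{proof}

\begin{lemma}\label{lattice}
If $H,H'\ge1$, then a coset of a subgroup of index $d$ in $\Z^2$ has $O(HH'/d+H+H')$ points in $[-H,H]\times[-H',H']$.
\end{lemma}

\begin{proof}
If these points are collinear, then there are $O(H+H')$ of them. Otherwise they are the vertices of a triangulation of their convex hull, and each triangle has area at least $d/2$.
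\end{proof}

\section{Local Correlations and the Proof of Theorem~\ref{mainthm}}\label{proofs}

In this section the $m_i$ always satisfy $m_1+m_2=m_3+m_4$, and we put
\[
\Delta_0:=(m_1-m_3)(m_1-m_4)=m_3m_4-m_1m_2,\qquad \Delta:=(m_1+m_2)\Delta_0.
\]
The symbol $\sum_i^\pm$ denotes a sum over $1\le i\le4$ with signs $+,+,-,-$.

\subsection{The real place}

\begin{proposition}\label{real}
If $\mu>0$ and the $m_i$ are real numbers in $[\mu,2\mu]$, then
\[
I(m_1,\dots,m_4):=\int_0^\infty\prod_{i=1}^4\calK(m_iy)\,y\,dy\ll\frac{\log T}{\mu^2+T|\Delta_0|}.
\]
\end{proposition}

\begin{proof}
H\"older's inequality gives $|I|\le\mu^{-2}I(1,1,1,1)$. By Lemma~\ref{standard} (1), this suffices when $|t|\le1$, so we assume that $t>1$. Formula 6.578.10 of \cite{GR} specializes to
\[
\int_0^\infty K_{it}(m_1y)K_{it}(m_2y)J_0(sy)\,y\,dy=\frac{\pi\sin(t\theta)}{2m_1m_2\sinh(\pi t)\sinh\theta},\qquad\cosh\theta=\frac{m_1^2+m_2^2+s^2}{2m_1m_2}.
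\]
Put $A:=m_1m_2$, $B:=m_3m_4$, and $\sigma:=s^2+(m_1+m_2)^2$. Since $m_1+m_2=m_3+m_4$, the values of $\theta\geq 0$ for the two pairs satisfy
\[
\sigma=4A\cosh^2(\theta_A/2)=4B\cosh^2(\theta_B/2).
\]
Parseval's identity for the Hankel transform gives
\[
I=\frac{\pi^2}8\coth^2(\pi t)\int_{(m_1+m_2)^2}^\infty\sin(t\theta_A)\sin(t\theta_B)\frac{d\sigma}{AB\sinh\theta_A\sinh\theta_B}.
\]
In particular, $I(1,1,1,1)\ll\int_0^\infty\sin^2(t\theta)\,d\theta/\sinh\theta\ll\log T$.

It remains to show that $I\ll1/(t(B-A))$ when $A<B$. Let $\alpha:=\sqrt{\sigma-4A}$, $\beta:=\sqrt{\sigma-4B}$, and $\phi_\pm:=\theta_A\pm\theta_B$. We find that
\[
AB\sinh\theta_A\sinh\theta_B=\frac{\sigma\alpha\beta}4,\qquad\frac{d\phi_\pm}{d\sigma}=\frac{\beta\pm\alpha}{\alpha\beta\sqrt\sigma},\qquad\sinh\frac{\phi_\pm}2=\frac{\sqrt\sigma\,(\alpha\pm\beta)}{4\sqrt{AB}}.
\]
For either sign, the measure in our integral is therefore $|d\phi_\pm|/(\sqrt{AB}\sinh(\phi_\pm/2))$. Both functions $\phi_\pm$ are monotonic, and $\phi_+\ge\phi_-\ge\lim_{\sigma\to\infty}\phi_-=\log(B/A)$. Since $2\sin(t\theta_A)\sin(t\theta_B)=\cos(t\phi_-)-\cos(t\phi_+)$, we are left with two integrals
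\[
\frac1{\sqrt{AB}}\int\frac{\cos(t\phi)}{\sinh(\phi/2)}\,d\phi
\]
over subintervals of $[\log(B/A),\infty)$. By the second mean value theorem, each of them is $\ll(t\sqrt{AB}\log(B/A))^{-1}\ll1/(t(B-A))$.
\end{proof}

\subsection{The range $p\mid c$}

In the next three subsections we fix $p\mid M$ and write $b=b_p$.

\begin{proposition}\label{typeA}
If $p\mid c$, then $|b(m,c)|=\one_{\Z_p^\times}(m)$. Moreover, if the $m_i$ are units, then
\[
\E_{c\in p^\iota\Z_p}\,\one_{p\mid c}\,b(m_1,c)b(m_2,c)\overline{b(m_3,c)b(m_4,c)}\ll\frac{(\Delta,q)}q.
\]
\end{proposition}

\begin{proof}
We first compute $\Phi_z(1)$ for $z\in p\Z_p$. Put $\nu_0:=\Nm\kappa$, so that $\ord_p\nu_0=-\iota$. With $C_j$ the Catalan numbers, the series
\[
\nu:=\sum_{j\ge0}C_j\nu_0^{j+1}z^{2j}
\]
converges and satisfies $\nu=\nu_0+z^2\nu^2$. Let $s:=z\nu$. Then $\Nm(\kappa+s)=\nu$ and $s\in\kappa\frakP$. Replacing $v$ by $-(\kappa+s)v$ in \eqref{Phi}, we see that $\Phi_z(1)$ is a constant multiple of
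\[
\xi(1+s/\kappa)\psi(-s)\int_{\calO^\times}\xi(v)\psi\big(-\Tr\kappa v+s\Nm(v-1)\big)\,dv.
\]
Now replace $v$ by $v(1+w)$, and average over $w\in\frakP^{\lceil a/2\rceil}$. By \eqref{kappa}, this restricts the integral to those $v$ with
\[
\kappa(1-v)+sv(\bar v-1)\in\kappa\frakP^{\lfloor a/2\rfloor},
\]
that is, to $v\equiv1\pmod{\frakP^{\lfloor a/2\rfloor}}$. For these $v$ we have $s\Nm(v-1)\in q\Z_p$. Hence the integral does not depend on $s$, and
\begin{equation}\label{pure}
\Phi_z(1)=\xi(1+s/\kappa)\psi(-s).
\end{equation}

By \eqref{scale}, we have $|\Phi_c|=1$ on $\calO^\times$. As $\Phi_c$ and $\Phi_0$ have the same $L^2$-norm, $\Phi_c$ vanishes elsewhere. Thus \eqref{weil} gives
\[
b(m,c)=\one_{\Z_p^\times}(m)\Phi_{c/m}(1).
\]
If $\iota=1$, then \eqref{weil} accounts only for the unit squares. The other square class follows by conjugating with $\mat\beta001$ for a nonsquare unit $\beta$, which preserves $c/m$.

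By \eqref{kappa}, the right side of \eqref{pure} is $\psi(\Psi(z))$, where $\Psi:=\Tr(\kappa\log(1+s/\kappa))-s$. (We return to the case $p=3$, $\iota=1$ below.) We have $d\Psi/ds=(\nu_0-s^2)/\nu$ and $dz/ds=(\nu_0-s^2)/\nu^2$. Therefore $\Psi'(z)=\nu$, and
\[
\Psi(z)=\sum_{j\ge0}\frac{C_j\nu_0^{j+1}}{2j+1}z^{2j+1}.
\]
The first elementary symmetric function of $1/m_1,1/m_2,-1/m_3,-1/m_4$ is $\Delta/(m_1m_2m_3m_4)$, and the third is $0$. By Newton's identities, all of their odd power sums lie in $\Delta\Z_p$. Writing $c=pX$, we obtain
\[
{\sum_i}^\pm\Psi(c/m_i)=p\nu_0\Delta\cdot H(X),\qquad H(X)=\sum_{j\ge0}\beta_j\frac{p^{(2-\iota)j}}{2j+1}X^{2j+1},
\]
with $\beta_j\in\Z_p$ and $\beta_0\in\Z_p^\times$. The function $H$ is simple, and so Lemma~\ref{simple} bounds our average by $p^{\iota-1}(p^{1-\iota}\Delta,q)/q\le(\Delta,q)/q$.

Finally, suppose that $p=3$ and $\iota=1$. Then the integrand has an extra factor which depends only on $X\bmod3$, and the coefficient of $X^3$ in $H$ may be a unit. However, $H$ is still an isometry on each class modulo $3$. The average therefore vanishes unless $q\mid3\Delta$, and in that case the trivial bound suffices.
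\end{proof}

\subsection{Bessel sums}

It remains to treat $\iota=0$ and $c\in\Z_p^\times$. Let $U$ be the group of norm one elements of $\calO/q\calO$, so that $|U|=q(1\pm1/p)$. For $0\le l\le n$, let $U_l$ be the subgroup of elements which are $1$ modulo $p^l$. The map $v\mapsto v/\bar v$ identifies $(\calO/q\calO)^\times/(\Z/q\Z)^\times$ with $U$. Using the Jacobi symbol, we define a character $\eta$ of $U$ and a \emph{Bessel sum} by
\[
\eta(v/\bar v):=\xi(v)\leg{\Nm v}q,\qquad J(\delta):=q^{-1/2}\sum_{r\in U}\eta(r)\psi(\Tr\delta r)\qquad(\delta\in\calO).
\]
If $p$ is exceptional, then $\eta$ is trivial. Otherwise $\eta$ is nontrivial on $U_{n-1}$, and so $J$ vanishes on $p\calO$.

\begin{lemma}\label{kummer}
The function $\Phi_c$ is supported on $\calO$. There is a $\gamma(c)$ of absolute value $1$ for which
\[
\Phi_c(u)=\gamma(c)\,\psi\Big(-\frac{\Nm u}{2c}\Big)J\Big(-\frac{u^2}{4c}\Big)\qquad(u\in\calO).
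\]
In particular, if $m$ is a unit, then $b(m,c)=\gamma(c)\leg mq\psi(-\frac m{2c})J(-\frac m{4c})$.
\end{lemma}

\begin{proof}
In \eqref{Phi} the function $\xi(v)\psi(c\Nm v)$ has period $q\calO$, which gives the first claim. For $u\in\calO$, we regard the integral as a sum over $v\in(\calO/q\calO)^\times$, so that $|G|=q$.

Write $v=sv_0$, where $s\in(\Z/q\Z)^\times$ and $v_0$ runs over coset representatives. We may add the terms with $p\mid s$. Indeed, their sum over $s$ depends only on $v_0$ modulo $q/p$ and modulo scalars, while $\xi$ has conductor $q\calO$. The complete sum over $s$ equals
\[
\Big(\sum_{s\bmod q}\psi(s^2)\Big)\leg{c\Nm v_0}q\psi\Big(-\frac{(\Tr uv_0)^2}{4c\Nm v_0}\Big),
\]
and $(\Tr uv_0)^2/\Nm v_0=2\Nm u+\Tr(u^2v_0/\bar v_0)$. This proves the formula for $\Phi_c$. The last claim follows from \eqref{weil}, because $u^2=m\cdot u/\bar u$ and $J(\delta r)=\overline{\eta(r)}J(\delta)$ for $r\in U$.
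\end{proof}

From now on we put $D:=1/(16c^2)$. As $c$ runs over the units, $D$ runs twice over the unit squares. In the next two propositions it is essential that $D$ also runs over nonsquares.

\begin{proposition}\label{typeB}
For $j:=\ord_pm\ge1$ and $c\in\Z_p^\times$, the function $b(m,c)$ is a sum of at most two terms
\[
R(m)\,g(c)\,\psi\Big(-\frac m{2c}+\Xi(m^2D)\Big),\qquad|R(m)|\le(j+1)p^{j/4},\quad|g(c)|\le1.
\]
Each of the functions $\Xi$ has the property that, for $m_i\in p\Z_p$,
\[
\Big|\int_{\Z_p^\times}\psi\Big({\sum_i}^\pm\Xi(m_i^2D)\Big)dD\Big|\le\frac{(\Delta_0,q)}q.
\]
\end{proposition}

\begin{proof}
We apply \eqref{weil} and Lemma~\ref{kummer}. If $E$ is a field, then $b(m,c)=0$. Suppose that $E$ is split. Then the relevant elements are $u=(p^l,p^{-l}m)$ with $0\le l\le j$.

If $n=1$, then we take $\Xi=0$, and the last claim is trivial since $p\mid\Delta_0$. If moreover $p$ is exceptional, then $b(m,c)=\gamma(c)R(m)$, where
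\[
|R(m)|=p^{-1/2}\Big|(p-1)\sum_{l=1}^{j-1}\chi(p)^{2l-j}-\chi(p)^j-\chi(p)^{-j}\Big|.
\]
If $\pi_p$ is special, then $\chi(p)^2=p^{\pm1}$, and this equals $(p+1)p^{-(j+1)/2}$. Otherwise a quadratic twist of $f$ is unramified at $p$, and Lemma~\ref{standard} (1) gives $|\chi(p)|^{\pm1}\le p^{1/4}$. In both cases $|R(m)|\le(j+1)p^{j/4}$.

If $p$ is not exceptional, then only $u=(1,m)$ and $u=(m,1)$ contribute, and $|\xi(u)|=1$. We treat the first of these. The second is the same with $\bar\eta$ in place of $\eta$. Identifying $U$ with $(\Z/q\Z)^\times$, we have
\[
J\Big(-\frac{(1,m^2)}{4c}\Big)=\eta(-4c)\,q^{-1/2}S(m^2D),\qquad S(z):=\sum_{\alpha\in(\Z/q\Z)^\times}\eta(\alpha)\psi(\alpha+z/\alpha),
\]
and $|S(0)|=q^{1/2}$. This completes the case $n=1$.

For $n\ge2$, write $\eta(v)=\psi(\kappa_0\log v)$ on $1+p\Z_p$, where $\kappa_0\in\Z_p^\times$. Let $\alpha_z\in\Z_p[[z]]$ be the root of $\alpha^2+\kappa_0\alpha=z$ with $\alpha_0=-\kappa_0$. For $z\in p\Z_p$, put $s:=\alpha_z+\kappa_0\in p\Z_p$. The substitution $\alpha=\alpha_zv$ gives
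\[
S(z)=\eta(\alpha_z)\psi(2s)\sum_v\eta(v)\psi\big(-\kappa_0v+s(v-1)^2/v\big).
\]
As in the proof of \eqref{pure}, the last sum may be restricted to $v\equiv1\pmod{p^{\lfloor n/2\rfloor}}$, and so it does not depend on $s$. Hence $S(z)=S(0)\psi(\Xi(z))$, where $\Xi(z):=\kappa_0\log(\alpha_z/\alpha_0)+2s$. We have $\Xi'(z)=1/\alpha_z$, and so $\Xi(z)=\sum_{l\ge1}\beta_lz^l/l$ with $\beta_l\in\Z_p$ and $\beta_1\in\Z_p^\times$.

Now $m_1^{2l}+m_2^{2l}$ is an integral polynomial in $m_1+m_2$ and $m_1m_2$. Therefore $\sum_i^\pm m_i^{2l}$ is $\Delta_0$ times an integral form of degree $2l-2$ in the $m_i$, and for $l=1$ it is $2\Delta_0$. Since $p$ divides each $m_i$, it follows that $\sum_i^\pm\Xi(m_i^2D)=\Delta_0H(D)$ with $H$ simple. Lemma~\ref{simple} completes the proof.
\end{proof}

\subsection{Shifted convolutions of Bessel sums}

For units $m,m'$ and for \emph{every} $D\in\Z/q\Z$, we define the Hermitian kernel
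\[
F(m,m';D):=\frac1q\sum_{\substack{\delta\in\calO/q\calO\\ \Nm\delta=D}}J(m\delta)\overline{J(m'\delta)}.
\]
If $D=1/(16c^2)$, then the sum runs over a single $U$-orbit, and so
\begin{equation}\label{restrict}
F(m,m';D)=\frac{|U|}q\,J\Big(-\frac m{4c}\Big)\overline{J\Big(-\frac{m'}{4c}\Big)}.
\end{equation}

\begin{proposition}\label{typeC}
If the $m_i$ are units, then
\[
\frac1q\sum_{D\bmod q}F(m_1,m_3;D)F(m_2,m_4;D)\ll(n+1)\frac{(\Delta,q)}q.
\]
\end{proposition}

\begin{proof}
Put $h:=m_1-m_3=m_4-m_2$, $A:=m_1m_3$, and $B:=m_2m_4$. Then
\begin{equation}\label{AB}
\Delta=h(A-B),\qquad4(A-B)=(m_1+m_3)^2-(m_2+m_4)^2.
\end{equation}
We write $\calO=\Z_p[\sqrt d]$ with $d\in\Z_p^\times$, and we lift elements of $U$ to $\calO^1$. We represent the classes modulo $q$ by $\alpha=p^i\alpha'$, where $0\le i\le n$ and $\alpha'$ runs over units modulo $Q:=q/p^i$.

For $P\in\calO$, the Gauss sum $\sum_{\delta\in\calO/q\calO}\psi(\Tr\delta P+\alpha\Nm\delta)$ vanishes unless $p^i\mid P$. In that case it equals $\pm p^iq\,\psi(-\Nm P/\alpha)$, with a sign that does not depend on $P$. Since $\Nm(m_1r-m_3)=h^2+A(2-\Tr r)$, we obtain
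\[
\frac1q\sum_DF(m_1,m_3;D)\psi(\alpha D)=\pm\frac{|U|}{qQ}\sum_{\substack{r\in U\\ m_1r\equiv m_3\ (p^i)}}\eta(r)\psi\Big(\frac{A(\Tr r-2)-h^2}\alpha\Big).
\]
This is a finite analog of Weber's exponential integral (formula 6.633.2 of \cite{GR}). By Parseval's identity, it now suffices to prove that $K_i\ll(\Delta,q)/q$ for each $i$, where
\[
K_i:=\frac1{Q^2}\sum_{\alpha'}\ \sum_{\substack{m_1r\equiv m_3\ (p^i)\\ m_4r'\equiv m_2\ (p^i)}}\eta(r/r')\,\psi\Big(\frac{A(\Tr r-2)-B(\Tr r'-2)}{p^i\alpha'}\Big).
\]

\smallskip
\noindent{\it The case $i\ge1$.} The congruences force $r\equiv r'\equiv\pm1$, $m_3\equiv\pm m_1$, and $m_2\equiv\pm m_4$ modulo $p^i$. The signs agree, since each is $+$ exactly when $p\mid h$. For the upper sign we have $p^i\mid h$. For the lower sign, \eqref{AB} gives $p^{2i}\mid A-B$. This settles $i=n$, so suppose that $i<n$.

We write $r=\pm(\sqrt{1+dy^2}+y\sqrt d)^2$, where $y=p^iY$ and $Y$ runs modulo $Q$. Then $\Tr r=\pm(2+4dy^2)$. Expanding the logarithm of $\pm r$, we get $\eta(r)=\eta(\pm1)\psi(p^i\phi(Y))$. Here $\phi$ is a convergent power series over $\Z_p$ which is congruent modulo $p$ to $\beta Y$, for some unit $\beta$.

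For a unit $X$, the function $\phi(Y)+Y^2/X$ has a unique critical point $Y_0\in\Z_p$, which is found by iterating $Y_0=-X\phi'(Y_0)/2$. The critical value $L(X)$ is thus a convergent power series over $\Z_p$ with $L\equiv-\beta^2X/4\pmod p$. Moreover, we have
\[
\phi(Y)+Y^2/X=L(X)+X^{-1}(Y-Y_0)^2(1+p\phi_1(Y))
\]
for a convergent series $\phi_1$ over $\Z_p$. Taking $(Y-Y_0)\sqrt{1+p\phi_1(Y)}$ as a new variable gives
\[
\sum_{Y\bmod Q}\psi\big(p^i(\phi(Y)+Y^2/X)\big)=\psi(p^iL(X))\leg XQ\sum_{Y\bmod Q}\psi(p^iY^2).
\]
We apply this to the sums over $r$ and $r'$, and we find that
\[
|K_i|=\bigg|\int_{\Z_p^\times}\psi\bigg(p^iL\Big(\frac{\pm\alpha'}{4dA}\Big)-p^iL\Big(\frac{\pm\alpha'}{4dB}\Big)-\frac{(2\mp2)(A-B)}{p^i\alpha'}\bigg)d\alpha'\bigg|.
\]
For the upper sign, the phase is $p^i(A-B)$ times a simple function of $\alpha'$. For the lower sign, it is $p^{-i}(A-B)$ times a simple function. In each case this factor divides $\Delta$, and Lemma~\ref{simple} applies.

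\smallskip
\noindent{\it The case $i=0$.} We replace $1/\alpha'$ by $\alpha$, extend the sum to all $\alpha$ modulo $q$, and put $r'=\rho r$. The added terms vanish unless $p$ is exceptional, and so
\begin{equation}\label{K0}
K_0=\frac1q\sum_{\rho\in U}\overline{\eta(\rho)}\calN(\rho)-\one_{p\text{ exceptional}}\frac{|U|^2}{q^2},
\end{equation}
where $\calN(\rho)$ counts the $r\in U$ with
\begin{equation}\label{line}
\Tr(rw)\equiv2(A-B)\pmod q,\qquad w:=A-B\rho.
\end{equation}
Write $\rho=v/\bar v$ with $v=v_0+v_1\sqrt d\in\calO^\times$. The discriminant of \eqref{line} factors as
\begin{equation}\label{disc}
(A-B)^2-\Nm w=AB(\Tr\rho-2)=4dAB\,v_1^2/\Nm v.
\end{equation}
Let $p^j:=(A-B,q)$ and $p^l:=(v_1,q)$, so that $l$ is the largest index with $\rho\in U_l$. We make two observations.

(a) Suppose that $l\le j$ and $l<n$. After division by $p^l$, the congruence \eqref{line} has at most two roots modulo $p$, and by \eqref{disc} they are simple. By Hensel's lemma, $\calN(\rho)$ is at most $2p^l$ and depends only on $\rho$ modulo $p^{l+1}$.

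(b) Suppose that $j\le l$, that $j<n$, and that $w/p^j$ is a unit. The last condition is automatic if $j<l$. Then $rw/p^j$ runs over the elements with the same norm as $w/p^j$. Writing it as $(A-B)/p^j+y\sqrt d$, we get
\begin{equation}\label{count}
\calN(\rho)=p^j\cdot\#\big\{y\bmod p^{n-j}\ :\ y^2\equiv4AB(v_1/p^j)^2/\Nm v\big\}.
\end{equation}
If $j<l$, then $\Nm v$ is a square, and this number depends only on $l$.

By (a) and (b), $\calN$ is constant on every nontrivial coset of $U_{n-1}$. Such cosets exist only if $n\ge2$, and they contribute nothing to \eqref{K0}. It remains to consider $\rho\in U_{n-1}$.

If $j\le n-2$, then $2(n-1-j)\ge n-j$. So \eqref{count} is constant on $U_{n-1}$, and $K_0=0$.

If $j=n$, then (a) and the equality $\calN(1)=|U|$ give $K_0\ll1$.

If $j=n-1$, then $\calN\le2p^{n-1}$ on $U_{n-1}$. By \eqref{disc}, $w/p^j$ is a unit for all but at most two $\rho\in U_{n-1}$. With at most three exceptions, \eqref{count} therefore reads
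\[
\calN(\rho)=p^{n-1}\Big(1+\leg{AB\Nm v}p\Big).
\]
On $U_{n-1}$ we have $\overline{\eta(\rho)}\leg{\Nm v}p=\overline{\xi(v)}$, which sums to zero. The sum of $\overline{\eta(\rho)}$ is also zero unless $p$ is exceptional. In that case it contributes $|U|/q$, which cancels the last term of \eqref{K0} up to $O(1/p)$. Hence $K_0\ll1/p$.

In every case $K_0\ll p^j/q\le(\Delta,q)/q$.
\end{proof}

\subsection{Proof of Theorem~\ref{mainthm} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
We start from Lemma~\ref{reduction}. A bounded factor for each $p\mid M$ costs $O(M^\eps)$ in total, and so does $\prod_{p\mid M}(n+1)$.

The formulas above bound $\prod_pb_p(m,c_p)$ by a fixed power of $M|m|$, and $\calK(y)\ll e^{-y/2}$ for $y\ge\pi T$. Since $y\ge y_0$, the terms with $|m|>N_0MT(NT)^\eps$ contribute $O(1)$. We discard them, and then we extend the integral to all $y>0$.

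For each $p\mid M$ we split $b_p(m,c)$ into at most four pieces, of the following types:
\begin{enumerate}
\item[(A)] the part with $p\mid c$, which is supported on $p\nmid m$;
\item[(B)] one of the terms in Proposition~\ref{typeB}, supported on $p\nmid c$ and $p\mid m$;
\item[(C)] the part with $p\nmid c$ and $p\nmid m$.
\end{enumerate}
By Minkowski's inequality, we may fix one piece for each $p$ and restrict $m$ to a range $X<\pm m\le2X$, where $\frac12\le X\le N_0MT(NT)^\eps$. The two signs are treated in the same way, and we take $m>0$. Let $\mathcal I$ be the resulting integral, including the factor $M^{-2}$.

Let $a(m)$ be the product of $\lambda(m^*)$ with the factors that depend only on $m$. These are $\one_{p\nmid m}$ in type (A), $R(m)\one_{p\mid m}$ in type (B), and $\leg mq$ in type (C). We sort the $m$ according to $g=m/m^*$, and we let $\tau$ be the divisor function. Lemma~\ref{standard} (3) gives
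\begin{equation}\label{moment}
\sum_{X<m\le2X}|a(m)|^4\ll(NT)^\eps\sum_{g\mid M^\infty,\ g\le2X}\tau(g)^4g\cdot\frac Xg\ll X(NT)^\eps.
\end{equation}

In types (B) and (C), we remove the factor $\psi(-m/2c_p)$ by shifting $x_p$, and we bound the factors that depend only on $c_p$ by $1$. The fourth power in $\mathcal I$ then becomes the square of
\begin{equation}\label{herm}
\sum_{m,m'}a(m)\overline{a(m')}\,\calK\Big(\frac{2\pi my}M\Big)\calK\Big(\frac{2\pi m'y}M\Big)e\Big(\frac{(m-m')x}M\Big)\prod_{p\mid M}\psi((m-m')x_p)F_p(m,m').
\end{equation}
In types (A), (B), and (C), the kernel $F_p(m,m')$ is, respectively,
\[
\one_{p\mid c_p}b_p(m,c_p)\overline{b_p(m',c_p)},\qquad\psi\big(\Xi(m^2D_p)-\Xi(m'^2D_p)\big),\qquad\frac q{|U|}F(m,m';D_p),
\]
where $D_p=1/(16c_p^2)$ and we have used \eqref{restrict}. These kernels are Hermitian for every value of $D_p$. Hence \eqref{herm} is always real, and its square is nonnegative. At the cost of a factor $2$ for each $p$, we may therefore integrate $D_p$ over all of $\Z_p^\times$ in type (B), and over all of $\Z_p$ in type (C).

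Now we expand the square. The integrals over $x$ and the $x_p$ impose $m_1+m_2=m_3+m_4$. Proposition~\ref{real} with $\mu=2\pi X/M$, together with Propositions~\ref{typeA}, \ref{typeB}, and~\ref{typeC}, gives
\[
\mathcal I\ll\frac{(NT)^\eps}{X^2}\sum_{m_1+m_2=m_3+m_4}\frac{|a(m_1)a(m_2)a(m_3)a(m_4)|}{1+T|\Delta_0|/X^2}\cdot\frac{\mathfrak d}M,\qquad\mathfrak d:=\prod_{\text{(A), (C)}}(\Delta,q)\prod_{\text{(B)}}(\Delta_0,q).
\]
The quantities $|\Delta_0|$ and $|\Delta|$ are unchanged by the permutations of the $m_i$ which preserve the partition $\{\{1,2\},\{3,4\}\}$. By the inequality of arithmetic and geometric means, we may thus replace the numerator by $|a(m_1)|^4$.

Fix $m_1$ with $a(m_1)\ne0$, and put $h:=m_1-m_3$ and $h':=m_1-m_4$. Then $|h|,|h'|\le X$, and we have $\Delta_0=hh'$ and $m_1+m_2=2m_1-h-h'$. The divisor $\mathfrak d$ of $M$ can be written as $d_0d_1d_2$, where
\begin{equation}\label{divs}
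d_0\mid2m_1-h-h',\qquad d_1\mid h,\qquad d_2\mid h',
\end{equation}
and where $d_0$ has no prime factor of type (B). In particular, $(d_0,2m_1)=1$, and so \eqref{divs} forces $(d_0,d_1,d_2)=1$. For each of the $O(M^\eps)$ possible triples, the solutions $(h,h')$ of \eqref{divs} therefore form a coset of a subgroup of index $d_0d_1d_2\le M$ in $\Z^2$. Lemma~\ref{lattice} gives
\[
\sum_{|h|\le H,\ |h'|\le H'}\frac{\mathfrak d}M\ll M^\eps\Big(\frac{HH'}M+H+H'\Big).
\]
The pairs with $hh'=0$ contribute $O(X)$. Summing over dyadic ranges for the other pairs, we obtain
\[
\sum_{|h|,|h'|\le X}\frac{\mathfrak d/M}{1+T|hh'|/X^2}\ll(NT)^\eps\Big(\frac{X^2}{MT}+X\Big).
\]
Together with \eqref{moment}, this shows that
\[
\mathcal I\ll(NT)^\eps\Big(\frac X{MT}+1\Big)\ll N_0(NT)^\eps,
\]
which proves the theorem.

For a holomorphic newform of weight $k$, we take $\calK(y)=y^{(k-1)/2}e^{-y}$ and $T=2$. Then Proposition~\ref{real} follows from H\"older's inequality, with a constant depending on $k$, and the rest of the proof is unchanged.
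\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
H\"older's inequality gives
\[
\int_\Omega|f|^2d\mu_N\le\mu_N(\Omega)^{1/2}\|f\|_4^2,\qquad1=\|f\|_2^3\le\|f\|_1\|f\|_4^2,\qquad\|f\|_r\le\|f\|_\infty^{1-4/r}\|f\|_4^{4/r}.
\]
The three claims now follow from Theorem~\ref{mainthm} and \eqref{sup}.
\end{proof}

\end{document}
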